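# Products of mass-minimizing currents need not be minimizing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Federer asked in 1969 whether mass and comass are multiplicative under orthogonal exterior products. The geometric form of the question is whether the Cartesian product of two mass-minimizing real currents is minimizing. We show that all three statements are false, by arbitrarily large factors, already when one factor has dimension three. We also construct a calibrated cone $C$ with an isolated singularity such that $C\times C$ is not area-minimizing, and connected calibrated submanifolds of closed manifolds whose product is far from homologically minimizing.

## 1. Introduction

We identify $k$-vectors and $k$-forms on a Euclidean space $V$. For $\alpha\in\Lambda^kV$, let $|\alpha|$ be the Euclidean norm. The *comass* $\|\alpha\|^*$ is the maximum of $\langle\alpha,\zeta\rangle$ over unit simple $k$-vectors $\zeta$. The *mass* $\|\alpha\|$ is the dual norm, whose unit ball is the convex hull of the unit simple $k$-vectors.

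A normal current is *mass-minimizing* if it has least mass among normal currents with its boundary. An integral current is *area-minimizing* if it has least mass among integral currents with its boundary. For noncompact currents these conditions are imposed on compact pieces. Calibrated currents are mass-minimizing [HL1].

Let $V$ and $W$ be orthogonal Euclidean spaces.

1. Is $\|\varphi\wedge\psi\|^*=\|\varphi\|^*\|\psi\|^*$ for $\varphi\in\Lambda^pV$ and $\psi\in\Lambda^qW$? Equivalently, is a product of calibrations a calibration?
2. Is $\|\xi\wedge\eta\|=\|\xi\|\,\|\eta\|$ for $\xi\in\Lambda^pV$ and $\eta\in\Lambda^qW$? Equivalently, is $\mathbf M(S\times T)=\mathbf M(S)\mathbf M(T)$ for normal currents?
3. Is the Cartesian product of two mass-minimizing currents mass-minimizing?

Questions 1 and 2 are Federer's [F1, 1.8.4 and 4.1.8]. Question 3 is the real-coefficient form of Morgan's Problem 3.7 in [Br]. Zhang [Z2, §4] recently described it as long-standing and largely open.

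Our starting point is Zhang's construction [Z1] of metrics in which prescribed submanifolds are the real homological minimizers. On closed manifolds, Question 3 asks whether such control of minimizers survives Riemannian products.

### Previous results

- Both equalities hold if one factor is simple [F1, 1.8.4].
- Morgan [M] answered the questions positively if one factor has dimension or codimension at most two. He also did so if both factors have dimension three, or both have codimension three.
- Products of cones satisfying Lawlor's curvature criterion are mass-minimizing; see [Z2, §4].
- Liu [L] showed that products of *integral* homological minimizers can fail to minimize. His construction uses a gap between the least area in a class and in its multiples. Calibrated currents have no such gap, so this does not address Questions 1–3.

### New results

All three questions have negative answers. Below, $\star$ is the Hodge star, and a prime denotes an orthogonal copy.

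**Theorem A.** For every integer $r\ge4$ there are Euclidean spaces $V,W$ and explicit nonzero elements $\varphi\in\Lambda^3V$ and $\eta\in\Lambda^{\dim V-3}W$ such that
$$\text{(a)}\quad \|\varphi\wedge(\star\varphi)'\|^*>\frac{\sqrt r}{6}\,\|\varphi\|^*\,\|{\star\varphi}\|^*,
\qquad
\text{(b)}\quad \|\varphi\wedge\eta\|<\frac{8.46}{\sqrt r}\,\|\varphi\|\,\|\eta\|.$$

Part (a) alone would not settle Question 3, because a product might be calibrated by some form other than the product form. Part (b) is the obstruction to every such form.

**Theorem B.** For every $\varepsilon>0$ there are smooth compact oriented submanifolds with boundary $S$ and $T$ of Euclidean spaces, with $\dim S=3$, such that:

- each is a finite disjoint union of flat round disks of multiplicity one;
- each is calibrated by a constant form;
- $\partial(S\times T)$ bounds an **integral** current of mass less than $\varepsilon\,\mathbf M(S\times T)$.

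There are also calibrated integral counterexamples with a factor of codimension three (Remark 5.2). So the hypothesis "dimension or codimension at most two" in Morgan's theorem is sharp.

The failure also occurs in arbitrarily small neighbourhoods of a point.

**Theorem C.** There is a cone $C$, calibrated by a constant form and smooth away from its vertex, such that $C\times C$ is not area-minimizing. The cone is a finite union of oriented linear subspaces, any two of which meet only at $0$.

Finally, there are connected examples, and they need no special topology.

**Theorem D.** For every $\varepsilon>0$ there is an integer $d$ with the following property. Let $S\subset X$ and $T\subset Y$ be closed connected oriented submanifolds of closed connected manifolds, both nonzero in real homology. Suppose that
$$\dim S\ge3,\qquad \dim T\ge d,\qquad \dim X\ge2\dim S+d,\qquad \dim Y\ge2\dim T+d.$$
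Then $X$ and $Y$ have smooth metrics such that:

- $S$ and $T$ are calibrated by smooth closed forms, and are the unique mass minimizers in their real homology classes;
- in the product metric, the integral class of $S\times T$ contains a cycle of mass less than $\varepsilon\operatorname{vol}(S\times T)$.

### Method

We evaluate forms on a diagonal plane in $V\oplus V'$. This is analogous to the use of maximally entangled states in counterexamples to multiplicativity in quantum information [WH, HW]. Our 3-form is built from a Clifford module; it is the alternated structure tensor of one of Kaplan's H-type algebras [K]. It has bounded comass but large Euclidean norm.

To pass from comass to mass, we average the diagonal plane until only a single product $\varphi\wedge\eta$ remains. Complexifying the second factor is what allows the unwanted bidegrees to be removed without increasing mass.

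## 2. Conventions and standard facts

A *calibration* is a closed form of comass at most one. It calibrates an oriented plane if it takes the value one on that plane.

Mass and comass are invariant under orthogonal maps and under $\star$. They do not change when the ambient space is enlarged. If $e$ is a unit vector orthogonal to $V$, then $\|\xi\wedge e\|=\|\xi\|$ for $\xi\in\Lambda^pV$. Hence we may raise the degrees of $\xi$ and $\eta$, and enlarge their ambient spaces, without changing $\|\xi\wedge\eta\|/(\|\xi\|\|\eta\|)$. We call this *padding*.

Let $\Omega$ be a complex-multilinear alternating $k$-form on a Hermitian space. By Gram–Schmidt, the complex exterior product of $k$ unit vectors equals $\lambda\,u_1\wedge\dots\wedge u_k$, where $|\lambda|\le1$ and $(u_i)$ is a unitary frame. Therefore
$$\|\operatorname{Re}\Omega\|^*\le\max\{|\Omega(u_1,\dots,u_k)|:(u_i)\text{ a unitary frame}\}.\tag{1}$$

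For a compactly supported current $Z$, let $F_{\mathbb R}(Z)$ and $F_{\mathbb Z}(Z)$ be the infima of mass over normal, respectively integral, currents with boundary $\partial Z$. We use three standard facts.

**(F1)** Suppose normal currents $Z_k$ have supports in a fixed compact set, have bounded $\mathbf M(Z_k)+\mathbf M(\partial Z_k)$, and converge weakly to $Z$. Then they converge in flat norm [F1, 4.2.17]. In particular, $\limsup F_{\mathbb R}(Z_k)\le\mathbf M(Z)$.

**(F2)** If $Z$ is integral, then $F_{\mathbb R}(Z)=\lim_{m\to\infty}F_{\mathbb Z}(mZ)/m$ [F2, 5.8].

**(F3)** A weak limit of area-minimizing locally integral cycles with locally uniformly bounded mass is area-minimizing [S, Theorem 34.5].

## 3. Comass is not multiplicative

### The diagonal plane

Let $e_1,\dots,e_N$ be an oriented orthonormal basis of $V$. Choose $a_i,b_i\ge0$ with $a_i^2+b_i^2=1$. Then
$$\zeta=\bigwedge_{i=1}^N(a_ie_i+b_ie_i')$$
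is a unit simple $N$-vector in $V\oplus V'$. Expanding the product gives
$$\zeta=\sum_{I\subset\{1,\dots,N\}}c_I\;e_I\wedge(\star e_I)',\qquad c_I=\prod_{i\in I}a_i\prod_{i\notin I}b_i.\tag{2}$$
Suppose $\varphi\in\Lambda^pV$, and suppose $c_I$ has the same value $c$ for all $I$ with $\langle\varphi,e_I\rangle\ne0$. Then
$$\langle\varphi\wedge(\star\varphi)',\zeta\rangle=c\,|\varphi|^2.\tag{3}$$

**Example 3.1.** This identity already gives a counterexample to Question 1 on $\mathbb R^{28}\oplus\mathbb R^{28}$.

On $\mathbb C^{14}$ let $\sigma=\sum_{j=1}^7dz_j\wedge dw_j$ and $\varphi=\operatorname{Re}(\sigma^4/4!)$; compare [BH]. In any unitary 8-frame, the matrix of $\sigma$ has operator norm at most one, so its Pfaffian has modulus at most one. By (1), $\varphi$ and $\star\varphi$ are calibrations.

The form $\varphi$ consists of $\binom74 2^7=4480$ real monomials with coefficients $\pm1$. Taking all $a_i^2=2/7$ in (3) gives
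$$\|\varphi\wedge(\star\varphi)'\|^*\ge4480\left(\tfrac27\right)^4\left(\tfrac57\right)^{10}=\frac{10^{11}}{7^{13}}>1.03.$$

### A three-form from a Clifford module

Fix $r\ge4$. Choose skew-symmetric matrices $J_1,\dots,J_r$, acting irreducibly on some $\mathbb R^n$, with
$$J_aJ_b+J_bJ_a=-2\delta_{ab}I.$$
That is, take an irreducible real Clifford module with an invariant inner product. Necessarily $n\ge4$. For $t\in\mathbb R^r$, the matrix $J_t=\sum t_aJ_a$ satisfies $|J_tx|=|t||x|$.

Put $V=\mathbb R^r\oplus\mathbb R^n$ and $N=r+n$. For $v_i=(t_i,x_i)\in V$, define
$$\varphi(v_1,v_2,v_3)=\langle J_{t_1}x_2,x_3\rangle+\langle J_{t_2}x_3,x_1\rangle+\langle J_{t_3}x_1,x_2\rangle.\tag{4}$$
Thus $\varphi=\sum_{a=1}^r e_a\wedge\omega_a$, where $\omega_a$ is the Kähler form of $J_a$. In particular,
$$|\varphi|^2=rn/2.$$
Let $\varphi_{\mathbb C}$ be the complex-trilinear extension of $\varphi$ to $V\otimes\mathbb C$.

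**Lemma 3.2.** We have $\|\varphi\|^*\le\sqrt{4/3}$. Moreover, $|\varphi_{\mathbb C}(v_1,v_2,v_3)|\le\sqrt{8/3}$ for all unit vectors $v_i\in V\otimes\mathbb C$.

*Proof.* For unit vectors $v_i$, write $|t_i|=\sin\theta_i$ and $|x_i|=\cos\theta_i$ with $\theta_i\in[0,\pi/2]$. For real vectors, the modulus of (4) is at most
$$f=\sin(\theta_1+\theta_2)\cos\theta_3+\cos\theta_1\cos\theta_2\sin\theta_3.$$
Put $y=\cos(\theta_1+\theta_2)$. Then $0\le\cos\theta_1\cos\theta_2\le(1+y)/2$. By Cauchy–Schwarz,
$$f^2\le1-y^2+\tfrac14(1+y)^2\le\tfrac43.$$
For complex $t$, the operator norm of $J_t$ is at most $|\operatorname{Re}t|+|\operatorname{Im}t|\le\sqrt2\,|t|$. So the bound for complex vectors is $\sqrt2 f$. ∎

From now on use the standard basis of $\mathbb R^r\oplus\mathbb R^n$ in (2), and take
$$a_i^2=1/r\quad(i\le r),\qquad a_i^2=2/n\quad(i>r).$$
Every monomial of $\varphi$ has one index at most $r$ and two indices greater than $r$. For each such $I$, the coefficient $c_I$ equals
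$$c=\frac1{\sqrt r}\Big(1-\frac1r\Big)^{(r-1)/2}\cdot\frac2n\Big(1-\frac2n\Big)^{n/2-1}.$$
Since $(1-1/s)^{s-1}>1/e$ for $s>1$, we obtain
$$c\,|\varphi|^2>e^{-3/2}\sqrt r.\tag{5}$$

**Proof of Theorem A(a).** By (3) and (5), $\|\varphi\wedge(\star\varphi)'\|^*>e^{-3/2}\sqrt r$. By Lemma 3.2, $\|\varphi\|^*\|{\star\varphi}\|^*\le4/3$. Finally, $\frac43e^{3/2}<6$. ∎

## 4. Mass is not multiplicative

For a unit vector $t\in\mathbb R^r$, let $\rho_t(s)=2\langle s,t\rangle t-s$. The Clifford relations give
$$J_tJ_sJ_t^{-1}=J_{\rho_t(s)}.$$
Hence the orthogonal map $g_t=(\rho_t,J_t)$ of $V$ preserves $\varphi$. Let $G\subset O(V)$ be the closed subgroup generated by these maps.

**Lemma 4.1.** The invariant subspaces are $(\Lambda^1V)^G=0$ and $(\Lambda^3V)^G=\mathbb R\varphi$.

*Proof.* The group $G$ preserves each summand $\Lambda^i\mathbb R^r\otimes\Lambda^j\mathbb R^n$. Since $g_t^2=(I,-I)$, there are no nonzero invariants with $j$ odd.

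The maps $\rho_{e_b}$ act diagonally on monomials. A monomial of degree one or three in $\mathbb R^r$ changes sign under $\rho_{e_b}$ if it omits the index $b$. Such an index exists because $r\ge4$. So $\Lambda^1\mathbb R^r$ and $\Lambda^3\mathbb R^r$ have no nonzero invariants.

It remains to treat $\mathbb R^r\otimes\Lambda^2\mathbb R^n$. An invariant there is a linear family of skew matrices $K_s$ with
$$J_tK_sJ_t^{-1}=K_{\rho_t(s)}.$$
Thus $K_a:=K_{e_a}$ commutes with $J_a$ and anticommutes with $J_b$ for $b\ne a$. It follows that $J_a^{-1}K_a$ is symmetric and commutes with every $J_b$. Its eigenspaces are submodules, so irreducibility gives $K_a=\lambda_aJ_a$.

For $a\neq b$ and $t=(e_a+e_b)/\sqrt2$ we have $\rho_t(e_a)=e_b$, which gives $\lambda_a=\lambda_b$. The invariant is therefore a multiple of $\varphi$. ∎

**Proof of Theorem A(b).** Let $W=V'\otimes\mathbb C$, regarded as a real Euclidean space of dimension $2N$ containing $V'$. Put $q=N-3$. The diagonal plane $\zeta$ is a unit simple $N$-vector in $V\oplus W$, so $\|\zeta\|=1$.

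*Step 1: two averages.* Let $\Pi$ be the Haar average over $G$, acting on $V$ only. Let $R$ be multiplication by $e^{i\pi/q}$, acting on $W$ only, and set
$$\Pi'=\frac1{2q}\sum_{k=0}^{2q-1}(-1)^kR^k_*.$$
Each operator is an average of isometries of the mass norm. Hence
$$\|\Pi'\Pi\zeta\|\le1.\tag{6}$$

The circle of unit complex numbers acts on $\Lambda^\ell W\otimes_{\mathbb R}\mathbb C$ with weights $w$ satisfying $|w|\le\ell$ and $w\equiv\ell\pmod 2$. On the space of weight $w$, the operator $\Pi'$ is the identity if $w$ is an odd multiple of $q$, and is zero otherwise. So $\Pi'$ annihilates $\Lambda^\ell W$ unless $\ell\ge q$ and $\ell\equiv q\pmod2$.

By (2),
$$\Pi'\Pi\zeta=\sum_Ic_I\,(\Pi e_I)\wedge\Pi'(\star e_I)'.$$
The degree of $(\star e_I)'$ is $q+3-|I|$. Thus only $|I|=1$ and $|I|=3$ can contribute. By Lemma 4.1, $\Pi e_I=0$ when $|I|=1$, and $\Pi e_I=\langle e_I,\varphi\rangle\varphi/|\varphi|^2$ when $|I|=3$. Therefore
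$$\Pi'\Pi\zeta=\frac{c}{|\varphi|^2}\,\varphi\wedge\eta,\qquad\text{where }\eta:=\Pi'(\star\varphi)'\in\Lambda^qW.$$
Now (6) gives
$$\|\varphi\wedge\eta\|\le|\varphi|^2/c.\tag{7}$$

*Step 2: lower bounds for the factors.* By duality and Lemma 3.2,
$$\|\varphi\|\ge\sqrt{3/4}\;|\varphi|^2.\tag{8}$$

Let $\Omega$ be the complex-multilinear extension of $(\star\varphi)'$ to $W$, and put $\psi=\operatorname{Re}\Omega$. Since $\Omega$ has degree $q$, we have $R^*\psi=-\psi$. Hence
$$\langle\psi,\eta\rangle=\langle\psi,(\star\varphi)'\rangle=|\varphi|^2.$$

To bound the comass of $\psi$, extend a unitary frame $u_1,\dots,u_q$ to a unitary basis $u_1,\dots,u_N$ of $W$. In the complex exterior algebra, the definition of $\star$ gives
$$\varphi'\wedge u_1\wedge\dots\wedge u_q=\Omega(u_1,\dots,u_q)\,e_1'\wedge\dots\wedge e_N'.$$
Expand $\varphi'$ in the basis $(u_i)$. Only the coefficient of $u_{q+1}\wedge u_{q+2}\wedge u_{q+3}$ contributes to the left side. A unitary determinant has modulus one, so Lemma 3.2 gives
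$$|\Omega(u_1,\dots,u_q)|=|\varphi'_{\mathbb C}(\bar u_{q+1},\bar u_{q+2},\bar u_{q+3})|\le\sqrt{8/3}.$$
By (1), $\|\psi\|^*\le\sqrt{8/3}$. Therefore
$$\|\eta\|\ge\sqrt{3/8}\;|\varphi|^2.\tag{9}$$

*Step 3: conclusion.* Combining (5), (7), (8) and (9),
$$\frac{\|\varphi\wedge\eta\|}{\|\varphi\|\,\|\eta\|}\le\frac{4\sqrt2}{3\,c|\varphi|^2}<\frac{4\sqrt2\,e^{3/2}}{3\sqrt r}<\frac{8.46}{\sqrt r}.\qquad∎$$

The ratio is less than one for $r\ge72$, and tends to zero as $r\to\infty$.

## 5. From multivectors to surfaces

From here on, $V,W,\varphi,\psi$ denote general spaces and forms. A *calibrated arrangement* is a finite sum of oriented affine planes, all calibrated by one constant form.

**Proposition 5.1.** Let $0<\varepsilon\le1$. Suppose $\xi\in\Lambda^pV$ and $\eta\in\Lambda^qW$ satisfy $\|\xi\wedge\eta\|<\varepsilon\|\xi\|\|\eta\|$.

Then there are calibrated arrangements $A_1$ of $p$-planes in $V\oplus\mathbb R$ and $A_2$ of $q$-planes in $W\oplus\mathbb R$ with the following properties. Each consists of pairwise disjoint planes meeting the open unit ball. Their restrictions $S$ and $T$ to the unit balls satisfy
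$$F_{\mathbb Z}(S\times T)<\varepsilon\,\mathbf M(S\times T).$$

*Proof.* Normalize so that $\|\xi\|=\|\eta\|=1$. Neither is simple, so both have positive codimension.

*Step 1: real competitors.* Choose a calibration $\varphi$ with $\langle\varphi,\xi\rangle=1$. Write $\xi=\sum\lambda_i\xi_i$ as a finite convex combination of unit simple vectors, with all $\lambda_i>0$. Then $\varphi$ calibrates the plane $P_i$ of every $\xi_i$.

Let $L_{i,k}\subset P_i^\perp$ be a cubic lattice with $k\lambda_i$ points per unit volume. With $B_V$ the unit ball of $V$, put
$$S_k=\sum_i\sum_{a\in L_{i,k}}[\![(a+P_i)\cap B_V]\!].$$
This integral current is calibrated by $\varphi$. By convergence of Riemann sums, $S_k/k$ converges weakly to the constant field $\xi$ times Lebesgue measure on $B_V$. Moreover,
$$\mathbf M(S_k)/k\to|B_V|,\qquad\mathbf M(\partial S_k)=O(k).$$
Construct $T_k$ from $\eta$ in the same way.

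The currents $k^{-2}S_k\times T_k$ have bounded mass and bounded boundary mass. They converge weakly to $\xi\wedge\eta$ times Lebesgue measure on $B_V\times B_W$. By (F1),
$$\limsup_k\,k^{-2}F_{\mathbb R}(S_k\times T_k)\le\|\xi\wedge\eta\|\,|B_V||B_W|.$$

On the other hand, $S_k\times T_k$ is a finite sum of pieces of planes with no cancellation. Distinct planes overlap in measure zero, and coincident ones have the same orientation. Hence
$$k^{-2}\mathbf M(S_k\times T_k)=k^{-2}\mathbf M(S_k)\mathbf M(T_k)\to|B_V||B_W|.$$
We can therefore fix $k$ with $F_{\mathbb R}(S_k\times T_k)<\varepsilon\mathbf M(S_k\times T_k)$.

*Step 2: integral competitors.* By (F2), there is a positive integer $m$ with
$$F_{\mathbb Z}\big((mS_k)\times T_k\big)<\varepsilon\,\mathbf M\big((mS_k)\times T_k\big).\tag{10}$$

*Step 3: separating the disks.* List the disks of $mS_k$ with repetition. Translate their planes to distinct small heights in $V\oplus\mathbb R$, and let $A_1$ be the resulting arrangement. It is calibrated by the pullback of $\varphi$. Obtain $A_2$ from $T_k$ in the same way.

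As the heights tend to zero, $S\times T$ converges to $(mS_k)\times T_k$ in the integral flat norm, and the masses converge. Since $F_{\mathbb Z}$ is continuous in that norm, the strict inequality (10) persists. ∎

Theorem A(b) and Proposition 5.1 prove **Theorem B**.

**Remark 5.2.** The Hodge star of $V\oplus W$ sends $\xi\wedge\eta$ to $\pm(\star\xi)\wedge(\star\eta)$. So Theorem A(b) also gives examples whose first factor has degree $\dim V-3$. Steps 1 and 2 then produce calibrated integral currents, one of codimension three, whose product is not area-minimizing.

## 6. Cones

We show that calibrated arrangements, times a Euclidean factor, are limits of translates of calibrated cones with isolated singularities. The tool is the following construction. For a volume form it gives the Euler form studied in [GMM].

**Lemma 6.1.** Let $\varphi$ be a constant calibration of even degree $p\ge2$ on $V$, and let $E$ be a Euclidean space. There is a constant calibration on $V\otimes E$ that calibrates $P\otimes u$ for every $\varphi$-calibrated plane $P$ and every nonzero $u\in E$.

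*Proof.* Identify $V\otimes E$ with $\operatorname{Hom}(E,V)$, with the Hilbert–Schmidt norm. Let $g$ be a standard Gaussian vector in $E$, and let $\mu_p$ be the $p$-th moment of a standard real Gaussian. Define
$$\Theta(v_1,\dots,v_p)=\mu_p^{-1}\,\mathbb E\,\varphi(v_1g,\dots,v_pg).$$

If $|v|=1$, the singular value decomposition gives $|vg|^2=\sum s_j^2\gamma_j^2$, where $\sum s_j^2=1$ and the $\gamma_j$ are standard Gaussians. Convexity of $x\mapsto x^{p/2}$ gives $\mathbb E|vg|^p\le\mu_p$. For unit vectors $v_i$, Hölder's inequality then yields
$$|\Theta(v_1,\dots,v_p)|\le\mu_p^{-1}\,\mathbb E\prod_i|v_ig|\le1.$$

If $|u|=1$ and $(e_i)$ is an oriented orthonormal basis of $P$, then
$$\Theta(e_1\otimes u,\dots,e_p\otimes u)=\mu_p^{-1}\mathbb E\langle u,g\rangle^p=1.\qquad∎$$

**Proposition 6.2.** Let $A=\sum_{j=1}^m[\![a_j+P_j]\!]$ be a calibrated arrangement of $p$-planes in $V$. Assume that $0<p<\dim V$ and that $p$ and $\dim V$ are even.

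Then, in a larger Euclidean space, there are cones $C_\delta$ and points $z_\delta$ such that
$$C_\delta-z_\delta\to A\times\operatorname{End}(V)\qquad\text{as }\delta\to0.$$
Each $C_\delta$ is a calibrated arrangement of $m$ linear subspaces, any two of which meet only at $0$.

*Proof.* Take $E=\mathbb R\oplus V$, and identify
$$H:=\operatorname{Hom}(E,V)=V\oplus\operatorname{End}(V).$$
The form $\star\varphi$ has even degree and calibrates every $P_j^\perp$, where $\varphi$ is the calibration of $A$. Apply Lemma 6.1 to $\star\varphi$, and then take the Hodge star in $H$. The resulting calibration calibrates all the linear subspaces
$$Q_j^\delta=\big(P_j^\perp\otimes(1,-\delta a_j)\big)^\perp=\{(x,M):x-\delta Ma_j\in P_j\}.$$

Put $y_\delta=(0,\delta^{-1}I)\in H$. Then
$$Q_j^\delta-y_\delta=\{(x,M):x-a_j-\delta Ma_j\in P_j\}\longrightarrow(a_j+P_j)\times\operatorname{End}(V).$$
The limits carry the product orientations, for one orientation of $\operatorname{End}(V)$ that does not depend on $j$.

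The dimension $p+(\dim V)^2$ of $Q_j^\delta$ is even, so Lemma 6.1 applies again. Put $u_j^\delta=(1,j\delta^2)\in\mathbb R^2$ and
$$C_\delta=\sum_j[\![Q_j^\delta\otimes u_j^\delta]\!]\quad\text{in }H\otimes\mathbb R^2,\qquad z_\delta=y_\delta\otimes(1,0).$$
The cone $C_\delta$ is calibrated. Its planes meet pairwise only at $0$, because the vectors $u_j^\delta$ are pairwise linearly independent. Finally,
$$y_\delta\otimes u_j^\delta-z_\delta=O(\delta).$$
Hence $C_\delta-z_\delta$ converges, plane by plane, to $A\times\operatorname{End}(V)$ inside $H\otimes(1,0)$. ∎

**Proof of Theorem C.** Use Theorem A(b), padding and Proposition 5.1 to obtain calibrated arrangements $A_1,A_2$ of the same even dimension such that $A_1\times A_2$ is not area-minimizing.

Place them in orthogonal subspaces of an even-dimensional space $V$, and put $A=A_1+A_2$. The sum of their two calibrations is a calibration. Indeed, on orthonormal vectors with components $x_i,y_i$ in the two subspaces, its value is at most $|x_1||x_2|+|y_1||y_2|\le1$. So $A$ is a calibrated arrangement.

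The planes of $A\times A$ are distinct and include those of $A_1\times A_2$. Hence $A\times A$ is not area-minimizing.

Multiplying by a Euclidean factor does not restore minimality. To see this, suppose $Z-Z'=\partial Q$ with $\mathbf M(Z')<\mathbf M(Z)$, and let $K$ be an $\ell$-cube of side $L$. Then $Z\times K$ has the same boundary as $Z'\times K\pm Q\times\partial K$. The latter has mass at most $L^\ell\mathbf M(Z')+O(L^{\ell-1})$, which is less than $\mathbf M(Z\times K)$ for large $L$.

Let $C_\delta$ be given by Proposition 6.2. Translates of $C_\delta\times C_\delta$ converge to
$$A\times\operatorname{End}(V)\times A\times\operatorname{End}(V),$$
which is not area-minimizing. Each is a sum of a fixed number of planes, so their masses are locally uniformly bounded. By (F3), $C_\delta\times C_\delta$ is not area-minimizing for small $\delta$. ∎

## 7. Connected examples in closed manifolds

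The next lemma is a relative version of Zhang's gluing of forms and metrics [Z1]. Its pointwise linear algebra goes back to Harvey and Lawson [HL2].

**Lemma 7.1.** Let $S^p\subset X^m$ be a closed connected oriented submanifold of a closed connected manifold. Assume that $p\ge2$, $m\ge2p+2$, and $[S]\ne0$ in $H_p(X;\mathbb R)$.

Let $A\subset\mathbb R^m$ be a calibrated arrangement of pairwise disjoint $p$-planes, each meeting the open unit ball $B$. Let $\delta>0$.

Then there are an embedding $\overline B\subset X$ and a smooth metric on $X$ such that:

- the metric is Euclidean on $\overline B$;
- $S\cap\overline B=A\cap\overline B$, with orientations;
- $S$ is calibrated by a smooth closed form;
- $\operatorname{vol}(S\setminus B)<\delta$.

*Proof.* Let $\varphi$ be the calibration of $A$.

*Step 1: position.* Fix a coordinate ball $B_5\subset X$, and choose disjoint closed disks in $S$, one for each plane of $A$. Since $X$ is connected, the inclusion of $S$ is homotopic to a map carrying these disks diffeomorphically onto the components of $A\cap\overline B_4$, preserving orientation. Since $p<m$, the rest of $S$ can be pushed out of $B_3$ with the disks kept fixed.

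General position now gives an embedding whose image meets $B_2$ exactly in $A\cap B_2$. Homotopic embeddings are ambient isotopic when $m\ge2p+2$, by Whitney's theorem [W] and isotopy extension. After changing the chart, we may therefore assume $S\cap B_2=A\cap B_2$.

*Step 2: the form.* Choose a metric $h$ on $S$ that is Euclidean near $S\cap\overline B$ and has $\operatorname{vol}_h(S\setminus B)<\delta$. Let $\mu$ be its volume form.

Since $[S]\ne0$, there is a closed form $\Phi_0$ on $X$ with $\int_S\Phi_0=\int_S\mu$. By the Poincaré lemma in $B_2$, we can add an exact form to arrange $\Phi_0=\varphi$ near $\overline B$.

The form $\mu-\Phi_0|_S$ has integral zero and compact support in the connected manifold $S\setminus\overline B$. It therefore equals $d\beta$, with $\beta$ compactly supported there. Extend $\beta$ to $X$ with support disjoint from $\overline B$, and put $\Phi=\Phi_0+d\beta$. Then $\Phi$ is closed, $\Phi|_S=\mu$, and $\Phi=\varphi$ near $\overline B$.

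*Step 3: the metric.* Call a metric on an open set $U\subset X$ *admissible* if it induces $h$ on $S\cap U$ and gives $\Phi$ comass at most one.

For a fixed simple $p$-vector $\zeta$, the function $g\mapsto|\zeta|_g^{2/p}$ is concave, by Minkowski's determinant inequality. So convex combinations of admissible metrics are admissible. It suffices to construct admissible metrics locally and apply a partition of unity.

Near $\overline B$, use the Euclidean metric. Choose all other neighbourhoods disjoint from $\overline B$. Near a point outside $S$, use a large multiple of any metric.

Near a point of $S\setminus\overline B$, extend an oriented $h$-orthonormal frame of $S$ to vector fields $e_1,\dots,e_p$ with $\Phi(e_1,\dots,e_p)=1$. Define
$$\theta^i(v)=\Phi(e_1,\dots,e_{i-1},v,e_{i+1},\dots,e_p),\qquad 1\le i\le p.$$
Then $\theta^i(e_j)=\delta_{ij}$. Let $e_{p+1},\dots,e_m$ be a frame of the common kernel of the $\theta^i$. In the dual coframe,
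$$\Phi=\theta^1\wedge\dots\wedge\theta^p+(\text{terms with at least two indices}>p).$$

Declare $e_1,\dots,e_p,e_{p+1}/L,\dots,e_m/L$ to be orthonormal. In the corresponding orthonormal coframe, the extra terms have coefficients $O(L^{-2})$, uniformly on a smaller neighbourhood.

Given a unit simple $p$-vector $\zeta$, let $s$ be the operator norm of the orthogonal projection of its plane to $\operatorname{span}(e_{p+1},\dots,e_m)$. Then
$$\Phi(\zeta)\le\sqrt{1-s^2}+O(L^{-2})\,s^2\le1$$
for large $L$. This metric is admissible. ∎

**Proof of Theorem D.** We may assume $\varepsilon\le1$. Choose $r$ with $8.46/\sqrt r<\varepsilon$, and set $d=N+4$, where $N$ is as in Section 3.

By padding and Proposition 5.1, there are arrangements $A_1\subset\mathbb R^{\dim X}$ and $A_2\subset\mathbb R^{\dim Y}$, of dimensions $\dim S$ and $\dim T$, with the following property. If $Z$ is the product of their restrictions to the unit balls, then some integral current $Z'$ satisfies
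$$\partial Z'=\partial Z,\qquad\mathbf M(Z')<\varepsilon\mathbf M(Z).$$
By nearest-point projection, we may assume that $Z'$ is supported in the product of the closed unit balls.

Apply Lemma 7.1 to $(S,X,A_1)$ and to $(T,Y,A_2)$. The integral cycle
$$S\times T-Z+Z'$$
is homologous to $S\times T$, since $Z'-Z$ is a cycle in a product of balls. Its mass is at most $\mathbf M(Z')+O(\delta)$. For small $\delta$, this is less than $\varepsilon\operatorname{vol}(S\times T)$.

To obtain uniqueness, multiply the metric on $X$ by $1+\tau f$, where $f\ge0$ is smooth and vanishes exactly on $S$. For small $\tau>0$ the strict inequality persists. The calibration still calibrates $S$, and now has comass less than one off $S$.

Every real minimizer in $[S]$ is calibrated by this form, so it is supported on $S$. By the constancy theorem [F1, 4.1.31] it is a multiple of $S$. The multiple is one because $[S]\ne0$. Treat $Y$ in the same way. ∎

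## 8. Remaining questions

We have not optimized dimensions. The mass counterexample with $r=72$ uses a Clifford module of dimension $2^{36}$, whereas Example 3.1 needs only $\mathbb R^{28}$ for each factor. The smallest dimensions in which Questions 1–3 fail remain unknown.

The Euclidean surfaces in Theorem B, and the link of the cone in Theorem C, are disconnected. We do not know whether Theorem C holds with a connected smooth link.
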